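\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\renewcommand{\labelenumi}{\theenumi.}

\newcommand{\bQ}{\mathbb Q}
\newcommand{\bN}{\mathbb N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cU}{\mathcal U}
\newcommand{\fp}{\mathfrak p}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fB}{\mathfrak B}
\newcommand{\bR}{\mathbf R}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\E}{E}
\DeclareMathOperator{\N}{N}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Aut}{Aut}
\newcommand{\mat}[4]{\begin{pmatrix}#1&#2\\#3&#4\end{pmatrix}}

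\begin{document}

\title{Bounded generation of special linear groups over orders in division algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $R$ be an order, over a ring of $S$-integers, in a central division algebra over a number field, and let $n\ge2$. We prove that $\SL_n(R)$ is a product of finitely many cyclic subgroups if and only if $n\ge3$ or $R$ has infinitely many units. This settles the bounded generation problem for isotropic $S$-arithmetic groups of inner type~A. The main step factors an invertible matrix through ideals over a cyclic splitting field, and so transfers the problem to the units of that field. For $n=2$, totally definite quaternion algebras need a separate argument.
\end{abstract}

\maketitle

\section{Introduction}

A group $\Gamma$ is \emph{boundedly generated} if there are $\gamma_1,\ldots,\gamma_k\in\Gamma$ with $\Gamma=\langle\gamma_1\rangle\cdots\langle\gamma_k\rangle$. If $R$ is a ring with finitely generated additive group, then the elementary matrices with a given position form a finitely generated abelian group. Hence a bound on the lengths of factorizations into elementary matrices implies bounded generation.

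Carter and Keller \cite{CK} found such a bound for $\SL_n$, $n\ge3$, over rings of algebraic integers. Carter, Keller and Paige showed that $n=2$ may be included if there are infinitely many units (see \cite{Mo}, and \cite{MRS,JZ} for explicit bounds). Tavgen \cite{Ta} proved bounded generation for Chevalley groups of rank at least two and for most quasi-split groups. On the other hand, it fails for lattices in Lie groups of rank one \cite{Fu}, and for infinite $S$-arithmetic subgroups of anisotropic simple groups \cite{CRRZ}. A long-standing problem, usually attributed to Rapinchuk, asks whether it holds in all remaining cases, that is, for the $S$-arithmetic subgroups of every isotropic absolutely almost simple group of $S$-rank at least two over a number field (see \cite{ER,LM,CRRZ} for discussions).

Much less is known for groups that are not quasi-split. The closest earlier result is due to Erovenko and Rapinchuk \cite{ER}. It covers orthogonal groups in at least five variables if the Witt index is at least two, or if it is one and $S$ contains a finite place. This includes $\SL_2$ over a quaternion algebra when $S$ contains a finite place. Heald's thesis \cite{He} treats certain unitary groups and special linear groups over quaternion algebras, and we claim no novelty for the cases covered there. We know of no earlier result for a division algebra of degree at least three. Here we solve the problem for all groups $\SL_n(A)$ with $A$ a division algebra and $n\ge2$. These are the isotropic simply connected groups of inner type~A.

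Let $R$ be an order in $A$. Even if row operations reduce a matrix over $R$ to $\diag(u,1,\ldots,1)$, one is left with a unit $u$, and $R^\times$ is in general not boundedly generated. Our way of dealing with this loosely resembles Smertnig's work on sets of lengths in maximal orders \cite{Sm}, which builds on the ideal theory of Brandt, Asano and Murata. There, a factorization that is unavailable among elements is first carried out among one-sided ideals, principal or not. One then returns to elements by way of the ideal classes, and obtains a transfer to a commutative object. Here, for a cyclic splitting field $F$ with Galois group $\langle\sigma\rangle$ of order $d$, we look for a factorization $u=\eta\,\sigma(\eta)\cdots\sigma^{d-1}(\eta)$. The factors need not be integral, but they can be chosen to be isomorphisms between the conjugates of an ideal. As there are only finitely many ideal classes, this transfers the problem to the abelian group $\cO_F^\times$, at the price of enlarging the matrices (Section~\ref{sec:transfer}). Classical stability theorems lead back to $n\ge3$. In Section~\ref{sec:stability} we prove the stability theorem needed for $n=2$, and in Section~\ref{sec:proof1} we deduce the following.

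\begin{thm}\label{thm:main}
Let $\cO$ be the ring of integers of a number field $K$, let $A\ne K$ be a central division algebra over $K$, and let $R$ be an $\cO$-order in $A$. Suppose that $n\ge3$, or that $n=2$ and $A$ is not a totally definite quaternion algebra. Then $\SL_n(R)$ is boundedly generated.
\end{thm}

As in \cite{Sm}, the algebras left out are those that violate the Eichler condition. For them the answer depends on the center.

\begin{thm}\label{thm:definite}
Let $\cO$ be the ring of integers of a totally real number field $K$, and let $R$ be an $\cO$-order in a totally definite quaternion algebra over $K$. Then $\SL_2(R)$ is boundedly generated if and only if $K\ne\bQ$.
\end{thm}

The proof, in Section~\ref{sec:proof2}, descends along stabilizers of vectors in a quadratic space, as is done in \cite{ER}. The new point is that each step is made by a matrix over a commutative subring which depends on the vector. Together with the known cases, the two theorems give the full answer (Section~\ref{sec:proof3}).

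\begin{cor}\label{cor:main}
Let $K$ be a number field, $S$ a finite set of places containing the archimedean ones, $A$ a central division algebra over $K$, $R$ an $\cO_S$-order in $A$, and $n\ge2$. The following are equivalent.
\begin{itemize}
\item[(a)] $\SL_n(R)$ is boundedly generated.
\item[(b)] $n\ge3$ or $R^\times$ is infinite.
\item[(c)] The algebraic group $\SL_n(A)$ has $S$-rank at least two.
\end{itemize}
\end{cor}

We obtain no explicit bounds, and we do not treat outer forms or groups of other types.

\section{Preliminaries}

Modules are right modules, and matrices act on columns from the left. For a ring $R$ we write $e_{ij}(x)$ for the elementary matrices, $\E_n(R)$ for the group they generate, and $\E_n^{(r)}(R)$ for the set of products of at most $r$ of them. We embed $\GL_n(R)$ in $\GL_{n+1}(R)$ as the upper left corner. By Whitehead's identity, $\diag(x,x^{-1})\in\E_2^{(6)}(R)$ for $x\in R^\times$.

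From now on $\cO$ is the ring of integers of a number field $K$. A prime is a maximal ideal of $\cO$, and a subscript $\fp$ denotes completion. Orders are classical orders as in \cite{Re}, $\nr$ is the reduced norm, and $\SL_n$ is its kernel on $\GL_n$.

\subsection{Bounded generation}\label{sub:bg}
A subset of a group $\Gamma$ is \emph{bounded in $\Gamma$} if it lies in a finite product of cyclic subgroups of $\Gamma$. Finite sets and finitely generated abelian subgroups are bounded, and so are products and finite unions of bounded sets. Thus $\Gamma$ is boundedly generated as soon as one coset of a subgroup of finite index is bounded. It is well known that bounded generation passes to commensurable groups, to quotients, and to extensions by finite normal subgroups. In particular, for $\SL_n(R)$ it does not depend on the choice of the order $R$ in $A$.

If $R$ is an $\cO$-order, then $\cO^\times\SL_n(R)$ has finite index in $\GL_n(R)$, and $\cO^\times\cap\SL_n(R)$ is finite. So $\SL_n(R)$ is boundedly generated if $\GL_n(R)$ is.

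\subsection{Approximation}
We use the strong approximation theorem \cite[Theorem 7.12]{PR}: if $\mathbf G$ is a simply connected absolutely almost simple $K$-group that is non-compact at some archimedean place, then $\mathbf G(K)$ is dense in the group of finite adelic points. It applies to $\SL_n(A)$ for $n\ge2$. It also applies to $\SL_1(A)$ if $A\ne K$ is not a totally definite quaternion algebra.

\begin{lemma}\label{lem:open}
Let $\Lambda$ be an $\cO_\fp$-order in a central simple $K_\fp$-algebra $C$ of degree $m$, and let $x_0\in C$ generate an \'etale subalgebra $L_0$ of dimension $m$. If $x\in C$ is close enough to $x_0$, then $K_\fp[x]$ is conjugate to $L_0$ under $\Lambda^\times$. In particular, if $\Lambda$ contains the maximal order of $L_0$, then it contains that of $K_\fp[x]$.
\end{lemma}

\begin{proof}
The map $c\mapsto cx_0-x_0c$ is semisimple with kernel $L_0$, so $C=L_0\oplus[C,x_0]$. Hence $\Lambda^\times\times L_0\to C$, $(\gamma,y)\mapsto\gamma y\gamma^{-1}$, is a submersion at $(1,x_0)$. The generators of $L_0$ form an open subset of $L_0$, and the claim follows.
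\end{proof}

\subsection{Commutative orders}
For $k\in\bN$ fix $\omega(k)\in\bN$ that is divisible by the number of roots of unity of every number field of degree at most $k$. It is essential that the following bound does not depend on the order.

\begin{prop}\label{prop:comm}
For all $k$ and $n\ge2$ there is an $r$ with the following property. Let $L$ be a number field of degree at most $k$, and $B\subset\cO_L$ an order whose index is coprime to $\omega(k)$. If $n\ge3$ or $B^\times$ is infinite, then $\SL_n(B)=\E_n^{(r)}(B)$.
\end{prop}

\begin{proof}
By the theorem of Carter, Keller and Paige \cite[Theorem 1.2]{Mo}, we have $\E_n(B)=\E_n^{(r)}(B)$ with $r$ depending only on $n$ and $[L:\bQ]$. It remains to show $\SL_n(B)=\E_n(B)$.

Put $\ff=[\cO_L:B]\,\cO_L\subset B$. Since $B/\ff^2$ is finite, $\E_n(B)$ maps onto $\SL_n(B/\ff^2)$. So it suffices that the principal congruence subgroup $\SL_n(\cO_L,\ff^2)$ lies in the group $H$ generated by the $e_{ij}(x)$ with $x\in\ff$. Recall that $\ff$ is coprime to the number of roots of unity in $L$. If $n\ge3$, then $\SL_n(\cO_L,\ff^2)$ is therefore the normal closure in $\E_n(\cO_L)$ of the elementary matrices over $\ff^2$ \cite{BMS}, and this normal closure lies in $H$ \cite{Ti}. If $n=2$, then the theorem of Vaserstein and Liehl \cite{Va72,Li} says, for such $\ff$, that $H$ consists of all matrices in $\SL_2(\cO_L)$ with off-diagonal entries in $\ff$ and diagonal entries in $1+\ff^2$.
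\end{proof}

\subsection{Families}\label{sub:families}
Following van der Kallen \cite{vdK}, we express uniform bounds by means of direct products. Let $R$ be an $\cO$-order, $I$ a set, and $\bR=R^I$. The ring $R$ has stable range at most two \cite{Ba}, and hence so has $\bR$. For every such ring, the theorems of Bass and Vaserstein \cite{Ba,Va69} state:
\begin{equation}\label{eq:stab}
\GL_n\to K_1 \text{ is surjective for $n\ge2$, and has kernel $\E_n$ for $n\ge3$.}
\end{equation}

A \emph{family} $(P_i,\alpha_i)_{i\in I}$ consists of $R$-modules $P_i$, all isomorphic to direct summands of one module $R^N$, and automorphisms $\alpha_i$ of $P_i$. Then $\prod P_i$ is a finitely generated projective $\bR$-module, and $\prod\alpha_i$ has a class in $K_1(\bR)$. We write $\sim$ for the equality of classes. The class of a family is additive under composition. It does not change if the members are replaced by isomorphic pairs, or if identity maps are added as direct summands.

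\begin{lemma}\label{lem:rules}
\mbox{}
\begin{enumerate}
\item\label{r:elem} An element of $\GL_N(\bR)$ lies in $\E_N(\bR)$ if and only if, for some $r$, all its components lie in $\E_N^{(r)}(R)$.
\item\label{r:swap} If $\varphi_i\colon P_i\to Q_i$ and $\psi_i\colon Q_i\to P_i$ are homomorphisms such that $(P_i,1+\psi_i\varphi_i)$ and $(Q_i,1+\varphi_i\psi_i)$ are families, then these have the same class.
\item\label{r:finite} For every finite set $Y$ of pairs $(P,\alpha)$ there is a finite set $X\subset\GL_2(R)$ such that every family in $Y$ has the class of a family in $X$.
\end{enumerate}
\end{lemma}

\begin{proof}
1. After inserting identity matrices, all products of $r$ elementary matrices use one and the same sequence of positions.

2. Apply Gaussian elimination to $\left(\begin{smallmatrix}1&\psi_i\\-\varphi_i&1\end{smallmatrix}\right)$, with either diagonal entry as the pivot.

3. By \eqref{eq:stab} each member of $Y$ has a representative in $\GL_2(R)$. Partition $I$ according to the value of the family, and use that $K_1$ commutes with finite products.
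\end{proof}

\section{Factorization through ideals over a splitting field}\label{sec:transfer}

Let $A$ be a central division algebra over $K$ of degree $d\ge2$. Then $d$ is the least common multiple of the local indices of $A$. By the Grunwald--Wang theorem \cite[Chapter X]{AT}, there is a cyclic extension $F/K$ of degree $d$ whose local degrees equal the local indices of $A$ at all ramified and at all archimedean places. The field $F$ splits $A$, and so embeds in it.

\begin{center}
\emph{In this section $F\subset A$ is such a field, $\sigma$ generates its Galois group,\\ $R$ is a maximal order of $A$ containing $\cO_F$, and $m=3d$.}
\end{center}

For $u\in\SL_3(R)$ we put
\[
L=K[u],\qquad B=L\cap M_3(R),\qquad \widetilde L=L\otimes_KF,\qquad \widetilde B=B\otimes_\cO\cO_F .
\]
We let $\sigma$ act on the second factors, and write $\N$ for the norm from $\widetilde L$ to $L$ and for its completions.

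\begin{lemma}\label{lem:good}
There is a coset $\cU$ of a subgroup of finite index in $\SL_3(R)$ such that the following hold for every $u\in\cU$.
\begin{enumerate}
\item $L$ and $\widetilde L$ are fields, and $[L:K]=m$.
\item The index of $B$ in $\cO_L$ is coprime to $\omega(m[K:\bQ])$.
\item For every prime $\fp$ there is an $\eta_\fp\in\widetilde B_\fp^\times$ with $\N(\eta_\fp)=u$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be a finite set of primes containing the divisors of $\omega(m[K:\bQ])$, the primes that ramify in $F$, and a prime $\fp_0$ that splits completely in $F$.

Let $\fp\in\Sigma$. The unramified extension $L_0$ of $K_\fp$ of degree $m$ splits $A_\fp$, and so embeds in $M_3(A_\fp)$. All maximal orders of this algebra are conjugate. We may therefore assume that $M_3(R_\fp)$ contains the valuation ring of $L_0$. The elements of norm one in $L_0$ form a manifold of dimension $m-1>m/2$, so there are generators of $L_0$ of norm one arbitrarily close to $1$. By Lemma~\ref{lem:open} there is a non-empty open set $W_\fp\subset\SL_3(R_\fp)$ such that, for $u\in W_\fp$,
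\begin{itemize}
\item $K_\fp[u]$ is a field of degree $m$ whose valuation ring lies in $M_3(R_\fp)$, and
\item the binomial series for $u^{1/d}$ converges to a unit of $M_3(R_\fp)$.
\end{itemize}
By strong approximation some $u_0\in\SL_3(R)$ lies in all $W_\fp$. So do all elements of $\SL_3(R)$ congruent to $u_0$ modulo a suitable integer, and these form $\cU$.

Let $u\in\cU$. Since $F$ embeds in $K_{\fp_0}$, the algebra $\widetilde L$ embeds in the field $K_{\fp_0}[u]$. This gives 1. As $B_\fp$ is maximal for $\fp\in\Sigma$, we have 2. In 3 we take $\eta_\fp=u^{1/d}\in B_\fp^\times$ if $\fp\in\Sigma$. If $\fp\notin\Sigma$, then $\widetilde B_\fp$ is finite \'etale over $B_\fp$, which is a product of complete local rings with finite residue fields. The norm is surjective on units over these residue fields, and hence over $B_\fp$ by Hensel's lemma.
\end{proof}

We now factor $u$ into $d$ conjugate isomorphisms between ideals. The combination of a cyclic extension with Hilbert's Theorem 90 is reminiscent of Wang's proof that $SK_1(A)$ is trivial \cite{Wa}.

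\begin{prop}\label{prop:factor}
For every $u\in\cU$ there are an invertible fractional $\widetilde B$-ideal $\fB$ and an $\eta\in\widetilde L^\times$ such that
\[
\eta\,\sigma(\fB)=\fB\qquad\text{and}\qquad u=\eta\,\sigma(\eta)\cdots\sigma^{d-1}(\eta).
\]
\end{prop}

\begin{proof}
The field $L$ has degree $m$ and lies in $M_3(A)$, so it splits $A$. Hence a real place of $L$ lies over a place of $K$ at which $A$ has local index one, and this place splits completely in $F$. Together with Lemma~\ref{lem:good}.3, this shows that $u$ is everywhere a local norm for the cyclic extension $\widetilde L/L$. By the Hasse norm theorem, $u=\N(\eta)$ for some $\eta\in\widetilde L^\times$.

For almost all $\fp$ we have $\eta\in\widetilde B_\fp^\times$, and then we choose $\eta_\fp=\eta$ and $z_\fp=1$. For the other primes, Hilbert's Theorem 90 for the Galois algebra $\widetilde L_\fp/L_\fp$ gives $z_\fp\in\widetilde L_\fp^\times$ with $\eta/\eta_\fp=z_\fp/\sigma(z_\fp)$. Let $\fB$ be the lattice with completions $z_\fp\widetilde B_\fp$. It is locally principal, and
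\[
\eta\,\sigma(\fB_\fp)=\eta_\fp z_\fp\widetilde B_\fp=\fB_\fp
\]
for all $\fp$.
\end{proof}

Put $\widetilde R=R\otimes_\cO\cO_F$. We make $A$ into a module over $A\otimes_KF\cong M_d(F)$ by letting $F$ act by left multiplication and $A$ by right multiplication. This module is simple, and the endomorphism ring of $A^m$ is $M_m(F)$. A \emph{$\sigma$-lattice} is a pair $(P,\theta)$, where $P$ is an $\widetilde R$-lattice that spans a module isomorphic to $A^m$, and $\theta$ is an $R$-linear automorphism of $P$ with $\theta(zx)=\sigma(z)\theta(x)$ for $z\in\cO_F$ and $x\in P$. Under Morita equivalence the lattices $P$ are the fractional right ideals of $M_3(\widetilde R)$. Since $R$ is hereditary, they are projective over $R$.

\begin{lemma}\label{lem:classes}
There is a finite set $Y$ of $\sigma$-lattices with the following property. Every collection $(P_i,\theta_i)_{i\in I}$ of $\sigma$-lattices is a family, and its class is the sum of the classes of a family in $Y$ and of a family $(R,z_i)$ with $z_i\in\cO_F^\times$.
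\end{lemma}

\begin{proof}
By the Jordan--Zassenhaus theorem \cite[\S26]{Re}, the $\widetilde R$-lattices spanning $A^m$ fall into finitely many isomorphism classes. Choose representatives $Q$ and a $k\in\bN$ with $kR^m\subset Q\subset R^m$ for all of them. Let
\[
H=\{\,h\in\GL_m(\cO_F)\mid h\equiv1\bmod k\,\}.
\]
For $h\in H$ we have $(h-1)R^m\subset Q$, so $H\subset\Aut_{\widetilde R}(Q)$. The index is finite, because every automorphism of $Q$ that acts trivially on $k^{-1}Q/kQ$ lies in $H$. Two $\sigma$-lattice structures on $Q$ differ by an element of $\Aut_{\widetilde R}(Q)$. Hence there is a finite set $Y$ such that every $\sigma$-lattice is isomorphic to $(Q,h\theta')$ with $(Q,\theta')\in Y$ and $h\in H$.

Write $(P_i,\theta_i)\cong(Q_i,h_i\theta_i')$ accordingly. Lemma~\ref{lem:rules}.\ref{r:swap}, applied to $h_i-1\colon R^m\to Q_i$ and the inclusion $Q_i\to R^m$, gives $(Q_i,h_i)\sim(R^m,h_i)$. By Proposition~\ref{prop:comm} for $\cO_F$ and Lemma~\ref{lem:rules}.\ref{r:elem}, we have $(R^m,h_i)\sim(R,\det h_i)$.
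\end{proof}

Let $T=\{\,\diag(z,1)\mid z\in\cO_F^\times\,\}\subset\GL_2(R)$. This is a finitely generated abelian group.

\begin{thm}\label{thm:transfer}
There is a finite set $X\subset\GL_2(R)$ such that, for every set $I$, every element of $K_1(R^I)$ is the class of a family in $TX$.
\end{thm}

\begin{proof}
First consider a family $(R^3,u_i)$ with $u_i\in\cU$. Fix one member $u$, and let $\fB$ and $\eta$ be as in Proposition~\ref{prop:factor}. The map $\vartheta\colon x\mapsto\eta\,\sigma(x)$ is a $B$-linear automorphism of $\fB$. By the normal basis theorem, its determinant is $\N(\eta)\det(\sigma)=(-1)^{d-1}u$.

Being invertible over $\widetilde B$, the module $\fB$ is projective of rank $d$ over the one-dimensional noetherian domain $B$. Hence $\fB\cong B^{d-1}\oplus J$ with $J$ invertible, and $\fB\oplus J^{-1}\cong B^{d+1}$. As $d+1\ge3$, Proposition~\ref{prop:comm} and Lemma~\ref{lem:good}.2 give
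\begin{equation}\label{eq:theta}
\vartheta\oplus1\;\in\;\diag\big((-1)^{d-1}u,1,\ldots,1\big)\,\E_{d+1}^{(r)}(B),
\end{equation}
where $r$ does not depend on $u$.

The ring $B\subset M_3(R)$ acts on $R^3$ from the left. Put $P=\fB\otimes_BR^3$ and $\theta=\vartheta\otimes1$, and let $\cO_F$ act on $P$ through $\fB$. Then $P$ is a direct summand of $R^{3(d+1)}$ as an $R$-module, and it spans a space of dimension $3d^3=\dim_KA^m$. So $(P,\theta)$ is a $\sigma$-lattice. On tensoring \eqref{eq:theta} with $R^3$, each elementary matrix over $B$ becomes a product of nine elementary matrices over $R$. Therefore
\[
(R^3,(-1)^{d-1}u_i)\sim(P_i,\theta_i).
\]
By Lemma~\ref{lem:classes}, the class of $(R^3,u_i)$ is thus the sum of the class of a family in $T$ and of classes of families in fixed finite sets.

By \eqref{eq:stab}, an arbitrary element of $K_1(R^I)$ is the class of a family $g_i\in\GL_3(R)$. We can write $g_i=y_iz_iu_i$ with $y_i$ in a fixed finite set, $z_i\in\cO^\times$ and $u_i\in\cU$. Since $(R^3,z_i)\sim(R,z_i^3)$, the claim follows from Lemma~\ref{lem:rules}.\ref{r:finite}.
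\end{proof}

\section{Stability for $\GL_2$}\label{sec:stability}

\begin{center}
\emph{In this section $A$ is a central division algebra over $K$ of degree $d\ge2$, but not a\\ totally definite quaternion algebra, $R$ is a maximal order of $A$, and $\bR=R^I$.}
\end{center}

We show that the second statement of \eqref{eq:stab} holds for $\bR$ already when $n=2$. The arithmetic input is Lemma~\ref{lem:reduce}, which rests on Eichler's idea of finding units in prescribed residue classes \cite{Ei}.

\begin{lemma}\label{lem:primitive}
Let $M\subset R$ be an $\cO$-submodule of rank at least two and $c\in R$. If $c+M\not\subset\fp R$ for all primes $\fp$, then some element of $c+M$ lies in no $\fp R$.
\end{lemma}

\begin{proof}
Choose $0\ne y\in M$ and an $\cO$-linear form $\varphi$ on $R$ with $\varphi(y)=0$ and $\varphi(M)\ne0$. Let $\Pi$ be the finite set of primes with $y\in\fp R$. By the Chinese remainder theorem there is a $c'\in c+M$ with $c'\notin\fp R$ for all $\fp\in\Pi$, and we may arrange that $\varphi(c')\ne0$. If $k\in\cO$ and $c'+ky\in\fp R$, then $\fp\notin\Pi$ and $\fp$ divides $\varphi(c')$. Each of these finitely many primes excludes at most one residue class of $k$, so a suitable $k$ exists.
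\end{proof}

\begin{lemma}\label{lem:reduce}
Let $a,c,z\in R$ with $z\ne0$ and $R(1+za)+Rc=R$. Then there are $t_1,t_2,t_3,a_1\in R$ such that $1+a_1z\in R^\times$ and
\[
e_{21}(t_3z)\,e_{12}(t_2)\,e_{21}(t_1z)\binom{1+az}{cz}=\binom{1+a_1z}{0}.
\]
\end{lemma}

\begin{proof}
Put $\alpha=1+az$ and $\alpha'=1+za$, so that $z\alpha=\alpha'z$. Let $\Sigma$ consist of the primes that ramify in $A$ or divide $\nr(z)$, and let $\fm$ be their product.

We first find $c_1=c+t_1\alpha'$ that is a unit in $R_\fp$ for $\fp\in\Sigma$ and lies in no $\fp R$. If $\alpha'=0$, then $c$ is a unit and we take $c_1=c$. Otherwise, since the finite ring $R/\fm R$ has stable range one, some $c_0\in c+R\alpha'$ is a unit modulo $\fm$. The coset $c_0+\fm R\alpha'$ lies in no $\fp R$, and Lemma~\ref{lem:primitive} gives $c_1$. The matrix $e_{21}(t_1z)$ turns the given column into $(\alpha,\gamma)^t$, where $\gamma=c_1z\ne0$.

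Next we claim that, for every $\fp$, the coset $\alpha+R_\fp\gamma$ contains an element of reduced norm one. If $\fp\in\Sigma$, then $R_\fp\gamma=R_\fp z$, so the coset contains $1$. If $\fp\notin\Sigma$, then $R_\fp\cong M_d(\cO_\fp)$ and $z\in R_\fp^\times$. Hence $R_\fp\alpha+R_\fp\gamma=(R_\fp\alpha'+R_\fp c_1)z=R_\fp$. So the coset contains a unit $\varepsilon$, and equals $(1+R_\fp\gamma\varepsilon^{-1})\varepsilon$. Some row $\rho$ of $\gamma\varepsilon^{-1}$ is non-zero modulo $\fp$. For every column $x\in\cO_\fp^d$ we have $x\rho\in R_\fp\gamma\varepsilon^{-1}$, and $\det(1+x\rho)=1+\rho x$ takes every value in $\cO_\fp$. This proves the claim.

These cosets are open, and they equal $R_\fp$ for almost all $\fp$. By strong approximation for $\SL_1(A)$, there is an element $\alpha+t_2\gamma$ of reduced norm one with $t_2\in R$. It is a unit of the form $1+a_1z$. Then $1+za_1$ is a unit too, and $t_3=-c_1(1+za_1)^{-1}$ has the required property.
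\end{proof}

We call an element of $\bR$, or a row over $\bR$, \emph{regular} if none of its $I$-components is zero.

\begin{cor}\label{cor:relations}
\mbox{}
\begin{enumerate}
\item $\GL_2(\bR)$ acts transitively on the unimodular columns of length two.
\item $\E_2(\bR)$ is normal in $\GL_2(\bR)$, and $\cK=\GL_2(\bR)/\E_2(\bR)$ is abelian.
\item If $z\in\bR$ is regular and
\[
g=\mat{1+az}{b}{cz}{f},\qquad g'=\mat{1+za}{zb}{c}{f}
\]
lie in $\GL_2(\bR)$, then they have the same image in $\cK$.
\end{enumerate}
\end{cor}

\begin{proof}
1, 2. Apply Lemma~\ref{lem:reduce} with $z=1$ in each component. This gives 1, and shows that $\GL_2(\bR)$ is the product of $\E_2(\bR)$ and the diagonal group. The latter normalizes $\E_2(\bR)$. By Whitehead's identity, every element of $\cK$ has representatives of both forms $\diag(x,1)$ and $\diag(1,y)$. So $\cK$ is abelian.

3. In $\GL_2(A^I)$ we have $g'=DgD^{-1}$ with $D=\diag(z,1)$. Conjugation by $D$ takes $e_{21}(tz)$ to $e_{21}(t)$ and $e_{12}(t)$ to $e_{12}(zt)$. The first column of $g'$ is unimodular, so by Lemma~\ref{lem:reduce} we may assume $c=0$ and $1+az\in\bR^\times$. It remains to compare $\diag(1+az,f)$ and $\diag(1+za,f)$. Gaussian elimination on $\left(\begin{smallmatrix}1&a\\-z&1\end{smallmatrix}\right)$ shows that $\diag(1+az,1)$ and $\diag(1,1+za)$ have the same image in $\cK$, and the claim follows.
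\end{proof}

The relation in 3 is the one that occurs in Vaserstein's work on stabilization \cite{Va69}. We prove directly that it suffices.

\begin{prop}\label{prop:inj}
The kernel of $\GL_2(\bR)\to K_1(\bR)$ is $\E_2(\bR)$.
\end{prop}

\begin{proof}
By \eqref{eq:stab} we must show that $\GL_2(\bR)\cap\E_3(\bR)\subset\E_2(\bR)$. Let $G=\GL_3(\bR)$. Let $\cP\subset G$ be the subgroup of matrices with last row $(0,0,1)$, and $\cQ\subset G$ that of matrices with last column $(0,0,1)^t$. On both, the upper left $2\times2$ block defines a homomorphism $\chi$ to $\cK$. Put
\[
\Omega=\{\,g\in G\mid g_{33}\text{ is regular}\,\}\qquad\text{and}\qquad
s(z)=\begin{pmatrix}0&0&1\\0&1&0\\-1&0&z\end{pmatrix}.
\]

\smallskip
\noindent\textbf{Claim A.} Every $g\in\Omega$ can be written as $g=p\,s(g_{33})\,q$ with $p\in\cP$ and $q\in\cQ$, and $\delta(g)=\chi(p)\chi(q)$ depends only on $g$.

\smallskip
\emph{Proof of Claim A.} Let $z=g_{33}$. By the stable range condition and Corollary~\ref{cor:relations}.1, an element of $\cP$ takes the last column of $g$ to $(1,0,z)^t$, which is the last column of $s(z)$. This gives the decomposition. For the second assertion it suffices to show $\chi(p)=\chi(q)$ whenever $p\,s(z)=s(z)\,q$. In this case $p$ fixes $(1,0,z)^t$, so that
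\[
p=\begin{pmatrix}1+az&b&-a\\cz&f&-c\\0&0&1\end{pmatrix},\qquad
q=\begin{pmatrix}1+za&zb&0\\c&f&0\\a&b&1\end{pmatrix}
\]
for some $a,b,c,f\in\bR$. Now apply Corollary~\ref{cor:relations}.3.

\smallskip
In particular, $\delta(pg)=\chi(p)\delta(g)$ for $p\in\cP$ and $g\in\Omega$. Put $\tau=e_{32}(1)$.

\smallskip
\noindent\textbf{Claim B.} Let $(v_1,v_2,v_3)^t$ be the last column of $g\in G$. If $v_2$, $v_3$ and $v_2+v_3$ are regular, then $\delta(\tau g)=\delta(g)$.

\smallskip
\emph{Proof of Claim B.} In each component, $Rv_2$ contains $kR$ for some $k\in\bN$, and $R/kR$ has stable range one. Hence $(v_1+tv_3,v_2)^t$ is unimodular for some $t\in\bR$. Both $e_{13}(t)$ and $\tau e_{13}(t)\tau^{-1}=e_{13}(t)e_{12}(-t)$ lie in $\cP$ and are killed by $\chi$. Replacing $g$ by $e_{13}(t)g$, we may therefore assume that $(v_1,v_2)^t$ is unimodular. Choose $p\in\GL_2(\bR)$ that takes it to $(1,0)^t$. Then $pg=s(v_3)q$ with $q\in\cQ$, and $p\tau p^{-1}=e_{31}(\rho_1)e_{32}(\rho_2)$ for some $\rho_1,\rho_2\in\bR$. So
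\[
p\tau g=e_{31}(\rho_1)e_{32}(\rho_2)\,s(v_3)\,q=s(v_3+\rho_1)\,e_{12}(-\rho_2)\,q .
\]
Thus $\delta(p\tau g)=\chi(q)=\delta(pg)$, which proves the claim.

\smallskip
Say that a statement holds for \emph{generic} $g\in G$ if there are finitely many regular rows $\lambda\in\bR^3$ such that it holds whenever all $\lambda v$ are regular, where $v$ is the last column of $g$. Finitely many such conditions can always be met. Indeed, in each component we can take $v=(x_1,x_2,1)^t$, because finitely many proper affine $K$-subspaces of $A^2$ do not cover $R^2$. Moreover, if a statement holds for generic $g$, and $h\in G$ is fixed, then it holds at $hg$ for generic $g$.

Let $G_0$ be the set of $h\in G$ for which there is a $\kappa(h)\in\cK$ with $\delta(hg)=\kappa(h)\delta(g)$ for generic $g$. By the preceding remarks $\kappa(h)$ is unique, $G_0$ is a subgroup, and $\kappa$ is a homomorphism. We have $\cP\subset G_0$ with $\kappa|_{\cP}=\chi$, and $\tau\in G_0$ by Claim B. Since $e_{31}(x)=[\tau,e_{21}(x)]$ and $e_{32}(x)=[e_{31}(1),e_{12}(x)]$, it follows that $\E_3(\bR)\subset G_0$. This group is perfect and $\cK$ is abelian, so $\kappa$ is trivial on it. Hence $\chi$ is trivial on $\GL_2(\bR)\cap\E_3(\bR)$.
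\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof1}

By Section~\ref{sub:bg} we may assume that $R$ is the maximal order of Section~\ref{sec:transfer}, and it suffices to show that $\GL_n(R)$ is boundedly generated. Take $I=\GL_n(R)$, and let $g\in\GL_n(R^I)$ be the element whose component at $i$ is $i$ itself. By Theorem~\ref{thm:transfer}, there is an $x\in(TX)^I$ with the same class in $K_1(R^I)$. Then $gx^{-1}\in\E_n(R^I)$, by \eqref{eq:stab} if $n\ge3$ and by Proposition~\ref{prop:inj} if $n=2$. Reading this componentwise, we find an $r$ with
\[
\GL_n(R)=\E_n^{(r)}(R)\cdot T\cdot X .
\]
Each of the three factors is bounded in $\GL_n(R)$. \qed

\section{Proof of Theorem \ref{thm:definite}}\label{sec:proof2}

If $K=\bQ$, then $\SL_2(R)$ is a lattice in $\SL_2(\mathbb H)\cong\operatorname{Spin}(5,1)$. This Lie group has rank one, so $\SL_2(R)$ is not boundedly generated \cite{Fu}.

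\begin{center}
\emph{For the rest of this section $K\ne\bQ$, $A$ is a totally definite quaternion algebra over $K$,\\ $F\subset A$ is a quadratic subfield, and $R$ is a maximal order containing $\cO_F$.}
\end{center}

\subsection{Preliminaries}
Let $x\mapsto\bar x$ be the standard involution of $A$, and let $\perp$ refer to the norm form. For a quadratic subfield $L$, we have $x\perp L$ if and only if $x\bar a=ax$ for all $a\in L$, and then $\bar x=-x$. Fix $0\ne j\in R$ with $j\perp F$.

The hermitian matrices
\[
w=\mat{\alpha}{\beta}{\bar\beta}{\gamma}\qquad(\alpha,\gamma\in K,\ \beta\in A)
\]
form a quadratic space with the form $q(w)=\nr(\beta)-\alpha\gamma$. The group $\GL_2(A)$ acts by $g\cdot w=gwg^*$, where $g^*$ is the conjugate transpose. One checks on elementary and diagonal matrices that $q(g\cdot w)=\nr(g)q(w)$. For $x\in A$ put
\[
w_x=\mat{0}{x}{\bar x}{0},\qquad\text{and let}\qquad J=\mat{0}{1}{-1}{0}.
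\]
Note that $\diag(y,1)\cdot w_x=w_{yx}$. For $Z\subset A$, let $\Gamma_Z$ be the group of those $g\in\SL_2(R)$ that fix $w_x$ for all $x\in Z$.

\begin{lemma}\label{lem:stabilizer}
Let $L\subset A$ be a quadratic subfield. An element of $\SL_2(A)$ fixes $w_x$ for all $x\perp L$ if and only if it lies in $\SL_2(L)$.
\end{lemma}

\begin{proof}
For $x\perp L$ we have $w_x=Jx$, and so $g\cdot w_x=gJg^tx=\det(g)w_x$ for $g\in\GL_2(L)$. If $g\in\SL_2(A)$ fixes all these $w_x$, then it commutes with the scalars $w_xw_y^{-1}=xy^{-1}$ for $x,y\perp L$, $y\ne0$. These exhaust $L$, so $g\in\GL_2(L)$, and then $\det g=1$.
\end{proof}

\subsection{Reduction}
The theorem follows from the next proposition, which is proved in Section~\ref{sub:descent}.

\begin{prop}\label{prop:descent}
Let $Z=\emptyset$ or $Z=\{j\}$. If $\Gamma_{Z\cup\{1\}}$ is boundedly generated, then so is $\Gamma_Z$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:definite} for $K\ne\bQ$]
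Let $L_1=K(j)$ and $0\ne y\perp L_1$. Then $yL_1=L_1^\perp$. By Lemma~\ref{lem:stabilizer}, conjugation by $\diag(y,1)$ takes $\Gamma_{\{1,j\}}$ to a group commensurable with $\SL_2(\cO_{L_1})$. Since $\cO^\times$ is infinite, this group is boundedly generated (Proposition~\ref{prop:comm}). By Proposition~\ref{prop:descent}, so is $\Gamma_{\{j\}}$. Conjugation by $\diag(j,1)$ takes $\Gamma_{\{1\}}$ to a group commensurable with $\Gamma_{\{j\}}$. So $\Gamma_{\{1\}}$ is boundedly generated, and a second application of Proposition~\ref{prop:descent} shows the same for $\Gamma_\emptyset=\SL_2(R)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:descent}}\label{sub:descent}

\begin{lemma}\label{lem:hermitian}
Let $L\subset A$ be a quadratic subfield and $B=L\cap R$. Let $w$ be a hermitian matrix over $B$ with $q(w)=1$ and $w\equiv w_1\bmod 2B$. Then $w=h\cdot w_1$ for some $h\in\SL_2(B)$.
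\end{lemma}

\begin{proof}
The matrix
\[
y=ww_1=\mat{\beta}{\alpha}{\gamma}{\bar\beta}
\]
lies in $\SL_2(B)$, is congruent to $1$ modulo $2B$, and satisfies $w_1y^*=w=yw_1$. Put $k_\pm=(1\pm y)/2\in M_2(B)$ and $\tau_\pm=\det k_\pm=(2\pm\tr\beta)/4\in\cO$. Then $\tau_++\tau_-=1$. By the Cayley--Hamilton theorem $k_\pm^2=\pm\tau_\pm y$, and hence $k_\pm\cdot w_1=k_\pm^2w_1=\pm\tau_\pm w$. Since $J\cdot w_1=-w_1$, each of the matrices
\[
h_+=k_+\diag(\tau_+^{-1},1),\qquad h_-=k_-\diag(\tau_-^{-1},1)\,J,
\]
if defined, lies in $\SL_2(L)$ and takes $w_1$ to $w$. For every $\fp$, one of $\tau_\pm$ is a $\fp$-adic unit, so one of $h_\pm$ is defined and lies in $\SL_2(B_\fp)$.

Let $\mathbf S$ be the stabilizer of $w_1$ in $\SL_2(L)$, regarded as a $K$-group. Choose $0\ne\iota\in L$ with $\bar\iota=-\iota$. Conjugation by $\diag(\iota,1)$ takes $\mathbf S$ to the stabilizer of $w_\iota=\iota J$, which is $\SL_2$ over $K$. Let $h_0$ be one of $h_\pm$. The sets
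\[
\{\,s\in\mathbf S(K_\fp)\mid h_0s\in\SL_2(B_\fp)\,\}
\]
are open and non-empty, and for almost all $\fp$ they equal $\mathbf S(K_\fp)\cap\SL_2(B_\fp)$. By strong approximation some $s\in\mathbf S(K)$ lies in all of them. Take $h=h_0s$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:descent}]
For $g\in\Gamma_Z$ let $\beta(g)$ be the upper right entry of $g\cdot w_1$. Since $g$ is an isometry and $1\perp Z$, we have $\beta(g)\perp Z$.

Choose $x\in\cO_F\setminus\cO$ and put $g_0=e_{12}(2x)e_{21}(2)$. Then $g_0\in\Gamma_Z$ by Lemma~\ref{lem:stabilizer}, and $\beta(g_0)=1+8x$ generates $F$. Apply Lemma~\ref{lem:open} at the primes dividing $\omega(2[K:\bQ])$. It gives an even integer $N$ such that, for all $g\in\Gamma_Z$ with $g\equiv g_0\bmod N$, the field $L=K(\beta(g))$ is quadratic over $K$ and the index of $B=L\cap R$ in $\cO_L$ is coprime to $\omega(2[K:\bQ])$.

Let $g$ be such an element. As $g\equiv1\bmod2$, Lemma~\ref{lem:hermitian} gives $h\in\SL_2(B)$ with $h\cdot w_1=g\cdot w_1$. Since $L\perp Z$, we have $h\in\Gamma_Z$, and therefore $h^{-1}g\in\Gamma_{Z\cup\{1\}}$. The group $B^\times\supset\cO^\times$ is infinite. So by Proposition~\ref{prop:comm}, $h$ is a product of at most $r$ elementary matrices with off-diagonal entries in $R\cap Z^\perp$, where $r$ does not depend on $g$. By Lemma~\ref{lem:stabilizer}, the groups $e_{12}(R\cap Z^\perp)$ and $e_{21}(R\cap Z^\perp)$ lie in $\Gamma_Z$, and they are finitely generated abelian. Thus a coset of a subgroup of finite index is bounded in $\Gamma_Z$.
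\end{proof}

\section{Proof of Corollary \ref{cor:main}}\label{sec:proof3}

Each of (b) and (c) fails precisely if $n=2$, the set $S$ contains no finite place, and $A$ is $\bQ$, an imaginary quadratic field, or a definite quaternion algebra over $\bQ$. In these cases $\SL_2(R)$ is a lattice in a Lie group of rank one, and (a) fails by \cite{Fu}.

Assume (b). If $A=K$, then (a) holds by \cite{Mo,MRS}. Let $A\ne K$. If $S$ contains no finite place, then (a) follows from Theorems~\ref{thm:main} and~\ref{thm:definite}. If $S$ contains a finite place, $n=2$, and $A$ is a definite quaternion algebra over $\bQ$, then $\SL_2(A)$ is the spin group of the isotropic form $q$ in six variables, and \cite{ER} applies.

In the remaining cases let $\Pi$ be the set of primes in $S$, and choose $s\in\cO$ with $\cO_S=\cO[1/s]$. We may assume $R=R_0[1/s]$ for a maximal $\cO$-order $R_0$. We already know that $\SL_n(R_0)$ is boundedly generated.

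Let $\fp\in\Pi$. We claim that $\SL_n(A_\fp)=\E_n^{(r)}(A_\fp)\SL_n(R_{0,\fp})$ for some $r$. Since $A_\fp$ has stable range one, Gaussian elimination and Whitehead's identity reduce this to matrices $\diag(x,1,\ldots,1)$ with $\nr(x)=1$. Write $A_\fp=M_k(D)$ with a division algebra $D$, such that $R_{0,\fp}$ consists of the matrices over the valuation ring of $D$. Let $\pi$ be a uniformizer of $D$. By the elementary divisor theorem, $x=\varepsilon_1a\varepsilon_2$ with $\varepsilon_1,\varepsilon_2\in R_{0,\fp}^\times$ and $a=\diag(\pi^{a_1},\ldots,\pi^{a_k})$, where $\sum a_i=0$. Then $a$ is the commutator of a diagonal matrix and a cyclic permutation matrix. Hence $x=[b,c]\,\varepsilon_1\varepsilon_2$ with $b,c\in A_\fp^\times$. The claim follows from
\[
\diag([b,c],1)=\diag(b,b^{-1})\diag(c,c^{-1})\diag((cb)^{-1},cb).
\]

The ring $R$ is dense in $\prod_{\fp\in\Pi}A_\fp$, and the groups $\SL_n(R_{0,\fp})$ are open. Use a common sequence of positions for all $\fp\in\Pi$, and approximate the entries of the elementary matrices by elements of $R$. This gives $\SL_n(R)=\E_n^{(r')}(R)\SL_n(R_0)$ for some $r'$. Finally, let $t_{ij}$ be the diagonal matrix with $s$ in position $i$, with $s^{-1}$ in position $j$, and with $1$ elsewhere. Then $e_{ij}(R)\subset\langle t_{ij}\rangle\,e_{ij}(R_0)\,\langle t_{ij}\rangle$. So $\E_n^{(r')}(R)$ is bounded in $\SL_n(R)$, and (a) follows. \qed

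\end{document}
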